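# The regularity threshold for generic singular spectrum of quasi-periodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Damanik and Lenz proved that a generic continuous sampling function on $\mathbb T^d$ gives a quasi-periodic Schrödinger operator on $\mathbb R$ with no absolutely continuous spectrum. For almost every frequency, we prove this in $C^r(\mathbb T^d)$ for every $r<d-1$, and we show that for $r>d-1$ every sampling function produces absolutely continuous spectrum. For arbitrary minimal flows we obtain all Hölder exponents $r<1/2$. The generic conclusion is also stronger: for every phase and every nonzero coupling, the spectral measures are carried by a set of Hausdorff dimension zero. The discrete analogues hold as well.

## 1. Introduction

Let $d\ge2$, and let $\alpha\in\mathbb R^d$ have rationally independent coordinates, so that the flow $\omega+x\alpha$ on $\mathbb T^d$ is minimal. For real $f\in C(\mathbb T^d)$ consider
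$$H_{f,\omega}=-\frac{d^2}{dx^2}+f(\omega+x\alpha)\quad\text{in }L^2(\mathbb R).$$
For noninteger $r$, $C^r$ denotes the usual Hölder space.

### Previous results

Damanik and Lenz [DL] proved that $H_{f,\omega}$ has no absolutely continuous (a.c.) spectrum for generic $f\in C^0(\mathbb T^d)$. They obtained the same conclusion for $H_{\lambda f,\omega}$ and almost every $\lambda>0$. The discrete case is due to Avila and Damanik [AD1]. Later work, still in the $C^0$ topology, gives generic absence of eigenvalues [BD] and density of positive Lyapunov exponents [AD2]. Damanik and Gorodetski [DG] constructed particular small discrete potentials with point spectrum at some phase, with some Hölder regularity under arithmetic assumptions. For certain super-Liouville frequencies, even analytic potentials typically have no a.c. spectrum (Avila–Jitomirskaya; see the account in [C]). For typical frequencies, I know of no earlier generic singularity theorem in any Hölder topology.

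In the opposite direction, analytic potentials with Diophantine frequency have a.c. spectrum at high energy or small coupling [DS, E]. For discrete operators with Diophantine exponent $\tau$ and small $C^k$ potential, Cai [C] proved almost reducibility for $k>14\tau+2$ and purely a.c. spectrum for $k>35\tau+2$. Special rough potentials, such as Weierstrass functions, can also have a.c. spectrum [W].

### New results

Rescaling $x$ only rescales the energy and the coupling, so we assume $\alpha=(\beta,1)$ with $\beta\in\mathbb R^{d-1}$. Let $\|y\|$ be the sup-distance from $y$ to $\mathbb Z^{d-1}$, and put
$$\Delta(L)=\min_{1\le i\le L}\|i\beta\|,\qquad s_-=\liminf_{L\to\infty}\frac{\log L}{-\log\Delta(L)},\qquad s_+=\limsup_{L\to\infty}\frac{\log L}{-\log\Delta(L)},$$
$$r_*(\alpha)=\max\{s_-,\ s_+/2\}.$$
If $q>1$ is a continued fraction denominator of $\beta_1$, then $\Delta(q-1)\ge 1/(2q)$. Hence **$r_*(\alpha)\ge1/2$ for every minimal flow.**

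Let $\tau(\alpha)\in[d-1,\infty]$ be the infimum of those $\tau$ for which $\inf_{k\in\mathbb Z^d\setminus0}|k|^\tau|k\cdot\alpha|>0$. By Dirichlet's theorem and the Borel–Cantelli lemma,
$$r_*(\alpha)=\tau(\alpha)=d-1\quad\text{for almost every }\alpha .$$

A Borel set $\mathcal S\subset C^r$ is *prevalent* [HSY] if there is a random $h\in C^r$, with compactly supported law, such that for each $f\in C^r$ we have $f+h\in\mathcal S$ almost surely.

**Theorem A.** *Let $0\le r<r_*(\alpha)$. There is a dense $G_\delta$ set $\mathcal S\subset C^r(\mathbb T^d)$, prevalent if $r>0$, such that the following hold for every $f\in\mathcal S$, every real $\lambda\neq0$ and every $\omega\in\mathbb T^d$.*

1. *There is no real $E$ at which all solutions of $H_{\lambda f,\omega}u=Eu$ are polynomially bounded.*
2. *The real $E$ admitting a nonzero polynomially bounded solution form a set of Hausdorff dimension zero. This set carries all spectral measures of $H_{\lambda f,\omega}$. In particular, there is no a.c. spectrum.*

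**Theorem B.** *Let $r>\tau(\alpha)$ and $f\in C^r(\mathbb T^d)$. There is a set of energies of positive measure at which, for every $\omega$, all solutions are bounded. Hence every $H_{f,\omega}$ has nonempty a.c. spectrum.*

**Corollary.** *For almost every $\alpha$, absence of a.c. spectrum is generic in $C^r(\mathbb T^d)$ if $r<d-1$, and never occurs if $r>d-1$.*

Already for $r=0$, Theorem A strengthens both theorems of [DL]. Theorem B is a KAM result whose point is the exponent; it does not assert that the spectrum is purely a.c. I do not settle the endpoint $r=d-1$, or the optimal exponent for exceptional frequencies. The discrete case is treated in Section 8.

### Method

An orbit segment of length $\ell$ has a tubular neighbourhood of width about $\Delta(\ell)$, which is typically $\ell^{-1/(d-1)}$. A perturbation of height $1/\ell$ in this tube is therefore $C^r$-small when $r<d-1$. Such a perturbation acts on transfer matrices by rotations of the hyperbolic plane.

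Two rotations whose centres are $\delta$ apart generate a translation of length about $\delta$. Using $n$ such pairs at random produces a displacement of order $\sqrt n\,\delta$, which separates the centres of the rotations at the next length scale. Finitely many scales amplify a tiny initial perturbation to order one.

Placing random bumps along an orbit appears in [DG]. The $L^2$ arguments in Section 3 are in the spirit of Kesten's and Nash's estimates for random walks; for unitary representations in Schrödinger problems see [SVW]. Section 7 combines the classical scheme of [DS, E] with Moser's smoothing technique and Rüssmann's small-divisor estimate [R].

## 2. Two elementary perturbations

For real continuous $q$, let $M_q(I)\in SL_2(\mathbb R)$ be the transfer matrix of $u''=qu$ across a compact interval $I$.

The group $SL_2(\mathbb R)$ acts isometrically on the hyperbolic plane $\mathbb H$, and $\operatorname{dist}(Xi,i)=2\log\|X\|$. A matrix of trace $2\cos\theta$, $0<\theta<\pi/2$, is a rotation by $\pm2\theta$ about its *centre*. A matrix of trace $2\cosh(t/2)$, $t>0$, has *translation length* $t$. Its $k$-th power moves every point by at least $|k|t$.

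Let $U$ be any real fundamental matrix of $u''=qu$ with determinant one, and let $\mathbf u=(u_1,u_2)$ be its first row. The function
$$W(x,y)=u_1(x)u_2(y)-u_2(x)u_1(y)$$
solves the equation in $y$, with data $(0,1)$ at $y=x$. So if $|q|\le B$,
$$W(x,y)=(y-x)\bigl(1+O_B(|y-x|^2)\bigr)\qquad(|y-x|\le1).\tag{1}$$

**Lemma 1.** *Let $I=[a,b]$, and suppose $\mu=\int_I|w||\mathbf u|^2\le1$. Then $u''=(q+w)u$ has a fundamental matrix $UY$ with $Y(a)=\mathrm{Id}$ and $\|Y(x)-\mathrm{Id}\|\le e^\mu-1$ on $I$. With $G=\int_I w\,\mathbf u^T\mathbf u$,*
$$2-\operatorname{tr}\bigl(M_q(I)^{-1}M_{q+w}(I)\bigr)=\det G+O(\mu^3),\qquad \det G=\tfrac12\iint w(x)w(y)W(x,y)^2\,dx\,dy .\tag{2}$$
*The implied constant is absolute.*

*Proof.* Variation of constants gives
$$Y'=w\Gamma Y,\qquad \Gamma=\begin{pmatrix}-u_1u_2&-u_2^2\\u_1^2&u_1u_2\end{pmatrix},\qquad\|\Gamma\|=|\mathbf u|^2 .$$
This yields the bound on $Y$, and also $Y(b)-\mathrm{Id}=\int w\Gamma+O(\mu^2)$. The matrix $M_q(I)^{-1}M_{q+w}(I)$ is conjugate to $Y(b)$. Now use $2-\operatorname{tr}Y(b)=\det(Y(b)-\mathrm{Id})$ and $\det\int w\Gamma=\det G$. The formula for $\det G$ follows by expanding $W^2$. ∎

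A *pairing* is a measure-preserving involution of $[0,1)$ without fixed points. Call $w$ a *$B$-rotor* on $I$ if $w$ does not change sign on $I$ and $|w|\ge1/(B\ell)$ on a subinterval of some length $\ell\ge2$.

The next lemma requires no bound on $|I|$ or on the transfer matrices.

**Lemma 2.** *For $B\ge1$ there is $\theta_B>0$ with the following property. Suppose $w$ is a $B$-rotor on $I$ and $|q+tw|\le B$ on $I$ for $0\le t\le1$. Then there is a pairing $\iota$, depending measurably on $q$, such that for every $t$*
$$\operatorname{tr}\bigl(M_{q+tw}(I)^{-1}M_{q+\iota(t)w}(I)\bigr)=2\cos\theta\quad\text{with }\theta\in[\theta_B,1/10].$$

*Proof.* Let $\mathbf u_t$ correspond to $q+tw$, and put $G_t=\int_I|w|\mathbf u_t^T\mathbf u_t$ and $g(t)=\sqrt{\det G_t}$. This number does not depend on the choice of $U$, and it is continuous in $(t,q)$.

By (1) and the determinant formula in (2), $\det\int\mathbf u_t^T\mathbf u_t$ over any unit subinterval is bounded below in terms of $B$. Since $\sqrt{\det}$ is superadditive on nonnegative $2\times2$ matrices, the rotor condition gives $g\ge g_B>0$.

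For given $t$, choose $U$ so that $G_t=g(t)\,\mathrm{Id}$. Apply Lemma 1 to the perturbation $(t'-t)w$. Writing $\zeta=|t'-t|g(t)$, we have $\mu=2\zeta$ and $\det G=\zeta^2$. We also have $G_{t'}=g(t)(\mathrm{Id}+O(\zeta))$ for the fundamental matrix $UY$. So we can fix $0<\gamma<\min\{g_B,1/100\}$ such that $\zeta\le\gamma$ implies
$$g(t')\le2g(t),\qquad \tfrac12\zeta^2\le2-\operatorname{tr}\bigl(M_{q+tw}(I)^{-1}M_{q+t'w}(I)\bigr)\le2\zeta^2.\tag{3}$$

Partition $[0,1)$ into the maximal dyadic intervals $Q$ satisfying $|Q|\min_{\overline Q}g\le\gamma$. The interval $[0,1)$ itself fails this condition. On each $Q$, maximality and (3) give $\gamma/2<|Q|g\le2\gamma$.

Let $\iota$ exchange the two halves of each $Q$ by translation. Then $|\iota(t)-t|g(t)\in[\gamma/4,\gamma]$, and (3) finishes the proof. ∎

**Lemma 3.** *For $B\ge1$ there are $\phi_B\in C_c^\infty(0,3)$ and $c_B\in(0,1)$ with the following property. Let $w$ be a translate of $\eta\phi_B$ supported in $I$, where $0<|\eta|\le c_B$. Suppose $|q+tw|\le B$ on $I$ for $0\le t\le1$. For the pairing $\iota(t)=t\pm\frac12$, the matrix $M_{q+tw}(I)^{-1}M_{q+\iota(t)w}(I)$ has translation length at least $c_B|\eta|$.*

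*Proof.* Take an odd $\phi\in C_c^\infty(-1,1)$ with $\int x\phi\ne0$, and set $\phi_B(x)=\phi((x-1)/b)$. By (1),
$$\tfrac12\iint\phi_B(x)\phi_B(y)W(x,y)^2\,dx\,dy=-b^4\Bigl(\int x\phi\Bigr)^2+O_B(b^6).$$
Fix $b=b(B)$ small, so that this is at most a negative constant. Normalize $U$ to be the identity at a point of $\operatorname{supp}w$. Then $\mu=O_B(|\eta|)$. For small $\eta$, (2) shows that the trace exceeds $2$ by at least a constant times $\eta^2$. ∎

## 3. Random products

Let $X=\cdots X_2X_1$ be a finite product of independent random elements of $SL_2(\mathbb R)$. Say that a factor has *generators* $R_\pm$ if it has the form
$$A\,R_+^{e_+}R_-^{e_-}A',$$
where $A,A',R_\pm$ are deterministic and $e_\pm\in\{0,1\}$ are independent fair bits.

**Lemma 4.**

(a) *Suppose at least $N$ factors have generators such that some word of length at most $4$ in these generators and their inverses has translation length at least $\delta$. Then for all $p,p'\in\mathbb H$ and $0<s\le\rho$,*
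$$\mathbb P\bigl(\operatorname{dist}(Xp,p')\le s\bigr)\le C_\rho\Bigl(\frac{1+s/\delta}{\sqrt N}\Bigr)^{1/3}.$$

(b) *For $\theta_0>0$ there is $\rho_0(\theta_0)$ with the following property. Suppose at least $N$ factors have generators with traces $2\cos\theta_\pm$, $\theta_\pm\in[\theta_0,1/10]$, and with centres at least $\rho_0$ apart. Then $\mathbb P(\|X\|\le e^{cN})\le Ce^{-cN}$, where $c,C>0$ are absolute.*

*Proof.* Let $\pi(X)v=v\circ X^{-1}$ be the unitary action on $L^2(\mathbb H)$. By independence, $\mathbb E\pi(X)$ is the product of the contractions $\mathbb E\pi(X_j)$. For a factor with generators $R_\pm$, this contraction is $\pi(A)P\pi(A')$, where
$$P=\tfrac14(1+\pi(R_+))(1+\pi(R_-)).$$
For $v\in L^2$ put $v'=\frac12(v+\pi(R_-)v)$. The parallelogram law gives
$$\varepsilon^2:=\|v\|^2-\|Pv\|^2=\tfrac14\|v-\pi(R_-)v\|^2+\tfrac14\|v'-\pi(R_+)v'\|^2 .$$
In particular $\|v-v'\|\le\varepsilon$, and therefore
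$$\|v-\pi(R_\pm)v\|\le4\varepsilon.\tag{4}$$

(a) Let $b_z$ be the $L^2$-normalized indicator of the open disc of radius $2s$ about $z$. Put $v_j=\mathbb E\,b_{X_j\cdots X_1p}$. If $\operatorname{dist}(z,p')\le s$, the discs about $z$ and $p'$ share a disc of radius $s$, so $\langle b_z,b_{p'}\rangle\ge c_\rho>0$. It thus suffices to bound the norm of the last $v_j$.

The norms $\|v_j\|$ are nonincreasing and start at $1$. So at one of the $N$ designated factors, the function $v=\pi(A')v_{j-1}$ satisfies (4) with $\varepsilon\le N^{-1/2}$. Let $g$ be the corresponding word, let $k=\lceil4s/\delta\rceil$, and put
$$\Pi=\frac1M\sum_{a=0}^{M-1}\pi(g^{ak}).$$
For each $z$, the functions $\pi(g^{ak})b_z$ are indicators of disjoint discs, up to normalization. Hence $\|\Pi b_z\|=M^{-1/2}$. Since $v$ is an average of functions $b_z$, we get $\|\Pi v\|\le M^{-1/2}$. By (4),
$$\|v\|\le\|\Pi v\|+\|v-\Pi v\|\le M^{-1/2}+16MkN^{-1/2}.$$
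If $k\le\sqrt N$, take $M=\lceil(\sqrt N/k)^{2/3}\rceil$. Otherwise the claim is trivial.

(b) The perpendicular bisector of the two centres splits $\mathbb H$ into two half-planes. If $\rho_0$ is large, each half-plane is seen from the centre outside it under an angle less than $2\theta_0$.

Let $\|v\|=1$. Choose a half-plane $D$ of the two with $\|v1_D\|\ge2^{-1/2}$, and let $R$ be the generator centred outside $D$. The sets $D,RD,R^2D$ are disjoint. By (4), $v$ has norm at least $2^{-1/2}-8\varepsilon$ on each of them. Thus $2^{-1/2}-8\varepsilon\le3^{-1/2}$, so $\varepsilon>1/100$. It follows that
$$\|\mathbb E\pi(X)\|\le(1-10^{-4})^{N/2}.$$
Let $D_t$ be the disc of radius $t$ about $i$; its area is at most $\pi e^t$. For $K\ge1$,
$$|D_1|\,\mathbb P(\|X\|\le K)\le\bigl\langle\mathbb E\pi(X)1_{D_1},1_{D_{1+2\log K}}\bigr\rangle\le CK(1-10^{-4})^{N/2}.$$
Take $K=e^{cN}$ with $c$ small. ∎

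## 4. Amplification across scales

Fix positive integers $m,J$ and a large integer $n$. Put
$$n_1=n^m,\qquad n_2=\dots=n_{J+1}=n,\qquad \ell_0=3,\qquad\ell_j=3n_j\ell_{j-1},\qquad T=9\ell_{J+1}.$$

We define a tree of intervals called *blocks*. The root $[0,T]$ has level $J+1$, and a block of level $j$ has length $9\ell_j$. A block $I$ of level $j\ge1$ is divided into consecutive thirds $I^-,I^0,I^+$. Its middle third is divided into $n_j$ blocks of level $j-1$, the *children* of $I$.

The *switches* of a block of level $j\geq1$ are the intervals $I^\pm$. A block of level $0$ has one switch, namely itself.

**Proposition 5.** *Let $q=q_0+\sum_a\xi_aw_a$ on $[0,T]$. Here the sum is finite, $q_0$ and the $w_a$ are continuous, the $\xi_a$ are independent and uniform in $[0,1)$, and $|q|\le B$ for all $\xi$. Suppose each switch $S$ is assigned an index $a(S)$ such that:*

* **(H1)** *At level $0$, $w_{a(S)}|_S$ is a translate of $\eta\phi_B$ supported in $S$. At higher levels it is a $B$-rotor.*
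* **(H2)** *If $S$ is a switch of a block $I$, of a child of $I$, or of a grandchild of $I$, then $w_{a(S)}=0$ on $I\setminus S$.*
* **(H3)** *$|\eta|\le c_B$ and $|\eta|\sqrt{n_1\cdots n_J}\ge n^{1/4}$.*

*Then for $n\ge n_0(B,J)$, with absolute constants $c,C>0$,*
$$\mathbb P\Bigl(\max_{0\le x\le T}\|M_q([0,x])\|\le e^{cn}\Bigr)\le CTe^{-cn}.$$

The same variable may serve many distant switches. This is what will allow the construction to fit on a torus.

*Proof.* **Step 1: bits and centres.** For a switch $S$ with index $a$, apply Lemma 2 or Lemma 3 on $S$ to the background $q-\xi_aw_a$. This gives a pairing $\iota$. Write $\{\xi_a,\iota(\xi_a)\}=\{t_0<t_1\}$ and $\xi_a=t_e$. We call $\{t_0,t_1\}$ the *pair* of $S$ and $e$ its *bit*. Let $M_0,M_1$ be the transfer matrices across $S$ for the values $t_0,t_1$.

For a block of level $0$ we have $M_q(I)=M_0(M_0^{-1}M_1)^e$. We regard this as having generators $R_+=M_0^{-1}M_1$ and $R_-=\mathrm{Id}$.

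For a block of higher level, write $Z=M_q(I^0)$ and use superscripts $\pm$ for $I^\pm$. Then
$$M_q(I)=M_0^+R_+^{e_+}R_-^{e_-}ZM_0^-,\qquad R_+=(M_0^+)^{-1}M_1^+,\quad R_-=ZM_1^-(M_0^-)^{-1}Z^{-1}.\tag{5}$$
Let $p^+$ be the centre of $R_+$ and $p^-$ the centre of $M_1^-(M_0^-)^{-1}$. The centre of $R_-$ is then $Zp^-$.

**Step 2: good and rich blocks.** Fix $\rho\ge\max\{\rho_0(\theta_B),\sin^{-2}\theta_B\}$. Then fix $\varepsilon>0$ with $C_\rho(4\rho\varepsilon)^{1/3}\le1/16$. Define
$$\delta_0=c_B|\eta|,\qquad\delta_j=\min\{1,\varepsilon\sqrt{n_j}\,\delta_{j-1}\}\quad(1\le j\le J).$$
For large $n$ we have $\varepsilon\sqrt n\ge1$ and, by (H3), $\delta_J=1$.

All blocks of level $0$ are called *good*. A block of level $1\le j\le J$ is *good* if $\operatorname{dist}(Zp^-,p^+)\ge\rho\delta_j$. A block of positive level is *rich* if at least half of its children are good. Thus all blocks of level $1$ are rich.

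For a good block of level $j$, some word of length at most $4$ in its generators and their inverses has translation length at least $\delta_j$. For $j=0$ this is Lemma 3. For $j\ge1$ we use the commutator. If the centres are at distance $b$, then
$$\operatorname{tr}(R_+R_-R_+^{-1}R_-^{-1})=2-\det(R_+R_--R_-R_+)=2+4\sin^2\theta_+\sin^2\theta_-\sinh^2b,$$
as one checks by placing the centres at $i$ and $ie^b$. So the translation length $t$ of the commutator satisfies
$$\sinh(t/4)\ge\sin^2\theta_B\,\sinh(\rho\delta_j)\ge\sinh\delta_j .$$

**Step 3: richness propagates.** Let $I$ have level $j+1\ge2$. We claim that
$$\mathbb P(I\text{ is not rich, but all its children are rich})\le2^{-n}.\tag{6}$$

Consider the switches of the grandchildren of $I$. By (H1) and (H2), their indices are distinct from one another and from the indices of the children's switches. Let $\mathcal F$ be generated by the pairs of the grandchildren's switches, together with all variables whose indices are not assigned to those switches. Condition (H2) has three consequences.

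* The pairing of each grandchild's switch is determined by the latter variables. Hence, given $\mathcal F$, the grandchildren's bits are independent and fair.
* For each grandchild, everything in the factorization from Step 1, other than its bits, is $\mathcal F$-measurable. So $\mathcal F$ determines which grandchildren are good and which children are rich.
* The points $p^\pm$ of each child are $\mathcal F$-measurable.

Given $\mathcal F$, the matrix $Z$ of a child is the product of the independent transfer matrices of its own children. Different children involve different bits, so the events that they are good are conditionally independent.

If a child is rich, apply Lemma 4(a) with $N=n_j/2$, $\delta=\delta_{j-1}$ and $s=\rho\delta_j$. The conditional probability that this child is not good is at most
$$C_\rho\Bigl(\frac{1+\rho\varepsilon\sqrt{n_j}}{\sqrt{n_j/2}}\Bigr)^{1/3}\le C_\rho(4\rho\varepsilon)^{1/3}\le\frac1{16}.$$
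The block $I$ has $n$ children. If all are rich, the conditional probability that more than half fail to be good is at most $2^n16^{-n/2}=2^{-n}$. This proves (6).

**Step 4: the root.** If the root is not rich, then some block of level at least $2$ is not rich although all its children are. There are at most $T$ blocks, so this has probability at most $T2^{-n}$.

Now condition as in Step 3, using the switches of the root's children in place of its grandchildren. Richness of the root is measurable for this conditioning. If the root is rich, then $\delta_J=1$ allows us to apply Lemma 4(b), with $N=n/2$, to the transfer matrix across its middle third. The norm of that matrix is at most $\max_x\|M_q([0,x])\|^2$. The proposition follows. ∎

## 5. Realization on the torus

**Lemma 6.** *Let $\ell\le L$ be positive integers and $v\in C_c^\infty(0,\ell)$. There are finitely many $F_a\in C^\infty(\mathbb T^d)$ with the following properties.*

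1. *If all $|\xi_a|\le1$, then $\|\sum_a\xi_aF_a\|_{C^r}\le C_{r,\alpha}\|v\|_{C^{\lceil r\rceil}}\Delta(L)^{-r}$.*
2. *For every $\omega$ and every closed interval $S$ of length at least $3\ell$, there are $a$ and $[x_0,x_0+\ell]\subset S$ such that*
$$F_a(\omega+x\alpha)=v(x-x_0)\quad\text{for }|x-x_0|\le L-\ell .$$

*Proof.* Write $\Delta=\Delta(L)$. Choose a maximal set $\mathcal A\subset\mathbb T^{d-1}$ such that the points $a+i\beta$, indexed by $a\in\mathcal A$ and $0\le i<\ell$, are pairwise at least $\Delta/10$ apart. This set is finite.

Take a smooth $\chi$ on $\mathbb T^{d-1}$ that equals $1$ for $\|y\|\le\Delta/10$, vanishes for $\|y\|\ge\Delta/5$, and satisfies $\|\chi\|_{C^k}\le C_k\Delta^{-k}$. For $a\in\mathcal A$ define
$$F_a\bigl((y,0)+x\alpha\bigr)=\sum_{i\in\mathbb Z}\chi(y+i\beta-a)\,v(x-i).$$
The right side is invariant under $(y,x)\mapsto(y+\beta,x-1)$, so it defines a smooth function on $\mathbb T^d$.

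For $0\le x<1$, only $-\ell<i\le0$ contribute. By separation, at most $C_d$ pairs $(a,i)$ contribute at any point. Derivatives of $\sum\xi_aF_a$ of order $k$ are therefore bounded by $C\|v\|_{C^k}\Delta^{-k}$. Interpolation gives (1).

By maximality, for every $y$ there are $a\in\mathcal A$ and $|i|<\ell$ with $\|y+i\beta-a\|<\Delta/10$. Applying this to translates of $y$, we find such an $i$ among any $2\ell-1$ consecutive integers. For this $i$ we have $\chi(y+i\beta-a)=1$. For $0<|i'-i|\le L$ we have $\|y+i'\beta-a\|\ge9\Delta/10$, so those terms vanish. Since every $\omega$ has the form $(y,0)+t\alpha$, this proves (2). ∎

For positive integers $K$ put
$$\mathcal P_K=\{(\omega,E,\lambda):\ \omega\in\mathbb T^d,\ |E|\le K,\ K^{-1}\le|\lambda|\le K\}.$$
Given $\sigma>0$, let $\mathcal U_K$ be the set of $f\in C^0(\mathbb T^d)$ for which there is $T\ge K$ such that
$$\max_{0\le x\le T}\|M_q([0,x])\|>\exp(T^\sigma)\quad\text{for all }(\omega,E,\lambda)\in\mathcal P_K,\tag{7}$$
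where $q(x)=\lambda f(\omega+x\alpha)-E$. These sets decrease with $K$. They are open in $C^0$ because $\mathcal P_K$ is compact.

**Proposition 7.** *Let $0<r<r_*(\alpha)$. There is $\sigma>0$ such that for every $K$ there is a random function $h_K$ with $\|h_K\|_{C^r}\le2^{-K}$ and*
$$\mathbb P(f+h_K\notin\mathcal U_K)\le2^{-K}\quad\text{whenever }\|f\|_{C^r}\le K .$$
*The function $h_K$ is a finite linear combination of fixed smooth functions, with independent coefficients uniform in $[0,1)$.*

*Proof.* Put $B=3K^2$, and use the scales of Section 4; $m$, $J$ and $\eta$ are chosen below. Fix $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$ and $\psi=1$ on $[1/3,2/3]$. For $0\le j\le J+1$, apply Lemma 6 with
$$\ell=\ell_j,\qquad L=L_j:=10\,\ell_{\min\{j+2,J+1\}},$$
and with the profile
$$v_0=\eta\phi_B,\qquad v_j(x)=\ell_j^{-1}\psi(x/\ell_j)\quad(j\ge1).$$
Let $h$ be the sum of all the resulting functions, each multiplied by its own independent uniform variable. Then
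$$\|h\|_{C^r}\le C_K\Bigl(\eta\,\Delta(L_0)^{-r}+\sum_{j=1}^{J+1}\ell_j^{-1}\Delta(L_j)^{-r}\Bigr).\tag{8}$$
Note that $L_0=270\,n^{m+1}$. For $j\ge1$ we have $\ell_j\ge n^m$ and $L_j\le90n^2\ell_j$.

*Case 1: $r<s_-$.* Choose $r<s<s_-$, so that $\Delta(L)\ge L^{-1/s}$ for all large $L$. Take
$$m>\frac{2}{1-r/s},\qquad\eta=n^{-m-1},\qquad J=m+4.$$
Then (8) is $O\bigl(n^{-(m+1)(1-r/s)}+n^{2-m(1-r/s)}\bigr)$, which tends to zero.

*Case 2: $r<s_+/2$.* Choose $2r<s<s_+$, and then $m$ with $(m-1)/2>(m+1)r/s$. Take
$$\eta=n^{-(m-1)/2},\qquad J=1.$$
All the $L_j$ now equal $270\,n^{m+1}$. There are arbitrarily large $L$ with $\Delta(L)\ge L^{-1/s}$. For each such $L$, take the largest $n$ with $270\,n^{m+1}\le L$. Since $\Delta$ is nonincreasing, (8) is $O(n^{-(m-1)/2+(m+1)r/s})$ along these $n$, and this tends to zero.

In both cases $m$ and $J$ are independent of $K$, and $\eta\sqrt{n_1\cdots n_J}=\sqrt n$. Also $T=3^{J+4}n^{m+J}$. Put $\sigma=1/(3(m+J))$. Take $n$ large in the relevant sequence, so that $\|h\|_{C^r}\le2^{-K}$, $T\ge K$ and $T^\sigma\le\sqrt n$.

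Fix $f$ with $\|f\|_{C^r}\le K$, and fix a parameter in $\mathcal P_K$. The random function $q(x)=\lambda(f+h)(\omega+x\alpha)-E$ satisfies $|q|\le B$. Assign an index to each switch of level $j$ by Lemma 6(2), using the $j$-th family. We check the hypotheses of Proposition 5, with $\lambda\eta$ in place of $\eta$.

* (H1) holds because $|\lambda v_j|\ge1/(K\ell_j)$ on an interval of length $\ell_j/3$ for $j\ge1$.
* (H2) holds because $L_j-\ell_j$ is at least the length of any block of level at most $j+2$.
* (H3) holds for large $n$, uniformly in $\lambda$.

It remains to treat all parameters at once. Take an $e^{-n^{2/3}}$-net of $\mathcal P_K$ with at most $C_Ke^{(d+2)n^{2/3}}$ points. By Proposition 5, we have $\max_x\|M_q([0,x])\|>e^{cn}$ at all net points, except with probability at most
$$C_Ke^{(d+2)n^{2/3}}Te^{-cn}.$$
This is less than $2^{-K}$ for large $n$.

Suppose that (7) fails for $f+h$ at some parameter. Moving to a nearest net point changes $q$ uniformly by at most $C_Ke^{-\min\{r,1\}n^{2/3}}$. In Lemma 1, with $U(x)=M_q([0,x])$, we then have
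$$\mu\le C_KT\,e^{2\sqrt n-\min\{r,1\}n^{2/3}}\le1$$
for large $n$. So the maximum at that net point is at most $e^{1+\sqrt n}\le e^{cn}$, and we are in the exceptional event. All the largeness conditions on $n$ are independent of $f$, so we may take $h_K=h$. ∎

## 6. Proof of Theorem A

**Genericity and prevalence.** Let $r>0$, and put $\mathcal S=C^r\cap\bigcap_K\mathcal U_K$. This is a $G_\delta$ set. Take the $h_K$ independent, and let $h=\sum_{K\ge K_0}h_K$. Its law is supported in a continuous image of a Hilbert cube, hence in a compact subset of $C^r$.

Fix $f\in C^r$. For $K\ge\max\{K_0,\|f\|_{C^r}+1\}$, condition on all summands other than $h_K$. Proposition 7 gives $\mathbb P(f+h\notin\mathcal U_K)\le2^{-K}$. Since the $\mathcal U_K$ decrease, $f+h\in\mathcal S$ almost surely. Thus $\mathcal S$ is prevalent. It is also dense, since $\|h\|_{C^r}\le2^{1-K_0}$ and $K_0$ is arbitrary.

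For $r=0$, use the sets $\mathcal U_K$ obtained for the exponent $1/4$, and the density of $C^{1/4}$ in $C^0$.

**Spectral consequences.** Fix $f\in\mathcal S$, $\lambda\ne0$ and $\omega$. Let $T_K\to\infty$ be the scales in (7). Assertion (1) is immediate from (7), since a polynomially bounded solution has a polynomially bounded derivative.

For (2), fix $R$ and consider $|E|\le R$. Let $M(x)$ be the transfer matrix from $0$ to $x$. Apply (7) at the phases $\omega$ and $\omega-T\alpha$, with $T=T_K$ and $K$ large. This shows that $\|M\|$ exceeds $\exp(T^\sigma/2)$ somewhere in each of $[0,T]$ and $[-T,0]$.

Suppose $E$ admits a nonzero polynomially bounded solution $u$. We may take $u$ real, and normalize $z=(u,u')^T$ by $|z(0)|=1$. Let $z^\perp$ be the rotation of $z$ by $\pi/2$. Constancy of the Wronskian gives
$$M(x)z(0)^\perp=b(x)z(x)+\frac{z(x)^\perp}{|z(x)|^2},\qquad b(0)=0.$$
Substitution in the differential equation gives $|b'|\le C|z|^{-2}$. Hence, on each of the two intervals,
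$$\max\|M\|\le CT\,\frac{\max|z|}{\min|z|^2}.$$
Since $z$ is polynomially bounded, $\min|z|\le\exp(-T^\sigma/5)$ on each interval for all large $K$.

Consequently there are integers $x_-<0<x_+$ with $|x_\pm|\le T+1$ and $|z(x_\pm)|\le C\exp(-T^\sigma/5)$. We have $|x_\pm|\ge2$ for large $K$, because $|z|$ is bounded below on $[-2,2]$.

Cut $u$ off smoothly within the two unit intervals at the ends of $[x_-,x_+]$. The resulting function $\tilde u$ satisfies
$$\|\tilde u\|_2\ge c,\qquad\|(H_{\lambda f,\omega}-E)\tilde u\|_2\le C\exp(-T^\sigma/5),$$
with constants depending only on $R$ and $\|\lambda f\|_\infty$. So $E$ lies within $C\exp(-T^\sigma/5)$ of a Dirichlet eigenvalue on $[x_-,x_+]$.

There are $O(T^2)$ such intervals, each with $O(T)$ eigenvalues below $R+1$. Thus there is a set $\mathcal N_K$, independent of $E$, consisting of $O(T_K^3)$ intervals of length $O(\exp(-T_K^\sigma/5))$, such that every energy under consideration belongs to
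$$\bigcup_{K_0}\bigcap_{K\ge K_0}\mathcal N_K .$$
Each of these intersections has Hausdorff dimension zero. Taking the union over $K_0$ and $R\in\mathbb N$ proves the dimension statement.

Finally, for a bounded potential, all spectral measures are carried by the energies admitting a nonzero polynomially bounded solution [S1, §C.5]. ∎

## 7. Proof of Theorem B

Fix $\tau(\alpha)<\tau<r$; in particular $\tau>d-1$. For $E=\kappa^2$ with $\kappa\geq1$, the vector $X=(\kappa^{1/2}u,\kappa^{-1/2}u')^T$ satisfies
$$X'=\bigl(\kappa\Omega+\kappa^{-1}f(\omega+x\alpha)\Lambda\bigr)X,\qquad\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad\Lambda=\begin{pmatrix}0&0\\1&0\end{pmatrix}.\tag{9}$$

Let $\varrho(\kappa)$ be the rotation number, that is, the mean clockwise angular velocity of a nonzero solution. It exists, is independent of $\omega$ and of the solution, and is continuous in $\kappa$ [JM]. It is unchanged by conjugacies that stay within $1/2$ of the identity. If the coefficient matrix of a system is everywhere within $\varepsilon$ of $\rho\Omega$, its rotation number is within $\varepsilon$ of $\rho$. In particular, $\varrho(\kappa)\to\infty$ as $\kappa\to\infty$.

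Put
$$\mathcal D=\{\varrho:\ |\varrho-\pi k\cdot\alpha|\ge(1+|k|)^{-\tau}\text{ for all }k\in\mathbb Z^d\}.$$
For large $R$, only those $k$ with $|\pi k\cdot\alpha-R|\le2$ can remove points from $[R,R+1]$. They satisfy $|k|\ge cR$, and at most $CN^{d-1}$ of them have $|k|\le N$. Therefore
$$|[R,R+1]\setminus\mathcal D|\le CR^{d-1-\tau}\to0.\tag{10}$$

Write $|F|_s$ for the supremum of $\|F\|$ on the complex strip $|\operatorname{Im}\omega|_\infty<s$.

**Lemma 8.** *Let $F:\mathbb T^d\to sl_2(\mathbb R)$ be analytic, and let $N\ge1$. Suppose that*
$$|\rho-\pi k\cdot\alpha|\ge\tfrac12(1+N)^{-\tau}\ \ (|k|\le N),\qquad t:=\sum_{|k|>N}e^{-\pi s|k|}\le1,\qquad N^\tau|F|_s\le c .$$
*Then there is $Y:\mathbb T^d\to sl_2(\mathbb R)$ with $|Y|_s\le CN^\tau|F|_s$ such that $e^Y$ conjugates the system $\rho\Omega+F$ to a system $\tilde\rho\,\Omega+\tilde F$, with $\tilde\rho$ constant and*
$$|\tilde F|_{s/2}\le(t+CN^\tau|F|_s)\,|F|_s .$$
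*The constants $c,C$ depend only on $\alpha$ and $\tau$.*

*Proof.* Let $F^N$ be the Fourier truncation of $F$ to $|k|\le N$, so that $|F-F^N|_{s/2}\le t|F|_s$. Put $\mathcal LY=\alpha\cdot\nabla Y-\rho[\Omega,Y]$. In a fixed eigenbasis of $[\Omega,\cdot\,]$, this operator acts on Fourier modes by the multipliers $2i(\pi k\cdot\alpha-\nu)$, with $\nu\in\{0,\pm\rho\}$.

For $|k|\le N$, the only zero multiplier corresponds to constant multiples of $\Omega$. We can therefore solve
$$\mathcal LY=F^N-a\Omega,$$
where $a\Omega$ is the antisymmetric part of the mean of $F$. We take the trigonometric polynomial solution of degree at most $N$ with no constant $\Omega$-component; it is real.

For each $\nu$, the nonzero numbers $\pi k\cdot\alpha-\nu$ with $|k|\le N$ are separated from each other and from zero by a constant times $N^{-\tau}$. The sum of their inverse squares is thus at most $CN^{2\tau}$. Cauchy–Schwarz and Parseval on each torus $\operatorname{Im}\omega=\text{const}$ give the bound on $Y$.

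Since $\mathcal L$ is a derivation, the conjugated coefficient matrix is
$$\rho\Omega+e^{-Y}Fe^Y-e^{-Y}\mathcal L(e^Y)=\rho\Omega+e^{-Y}Fe^Y-\int_0^1e^{-\zeta Y}(\mathcal LY)e^{\zeta Y}d\zeta .$$
We have $|\mathcal LY|_{s/2}\le3|F|_s$. On the smaller strip, the last expression is therefore $(\rho+a)\Omega+(F-F^N)+O(|Y|_s|F|_s)$. ∎

By the Jackson and Bernstein inequalities, $f=\sum_{j\ge0}f_j$, where the $f_j$ are real trigonometric polynomials with $|f_j|_{2^{-j}}\le C_02^{-jr}$. Set
$$s_j=2^{-j},\qquad\varepsilon_j=8C_0\kappa^{-1}2^{-jr},\qquad N_j=A(j+1)2^j.$$
Choose $A$ so large that the tail sum $t$ of Lemma 8 for $(s_j,N_j)$ is at most $2^{-r-2}$ for all $j$. Since $r>\tau$,
$$\sum_jN_j^\tau\varepsilon_j=O(1/\kappa).\tag{11}$$

Let $\mathcal K=\{\kappa\ge\kappa_0:\varrho(\kappa)\in\mathcal D\}$, with $\kappa_0$ large, and fix $\kappa\in\mathcal K$. We construct real-analytic $SL_2(\mathbb R)$-valued maps $P_j$ that conjugate (9), with $f$ replaced by $f_0+\dots+f_j$, to $\rho_j\Omega+F_j$, where
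$$|P_j-\mathrm{Id}|_{s_j}\le\tfrac12,\qquad|F_j|_{s_j}\le\varepsilon_j .$$
Start with $P_0=\mathrm{Id}$ and $\rho_0=\kappa$.

At step $j$, $P_j$ conjugates the full system (9) to one that is within $C\varepsilon_j$ of $\rho_j\Omega$ on the real torus. Hence $|\rho_j-\varrho(\kappa)|\le C\varepsilon_j$. By (11) and $\varrho(\kappa)\in\mathcal D$, Lemma 8 applies. It yields $Y_j$ and a remainder with $|\tilde F_j|_{s_{j+1}}\le\varepsilon_{j+1}/2$. Put
$$P_{j+1}=P_je^{Y_j},\qquad F_{j+1}=\tilde F_j+\kappa^{-1}f_{j+1}P_{j+1}^{-1}\Lambda P_{j+1}.$$
By (11), $P_{j+1}=e^{Y_0}\cdots e^{Y_j}$ stays within $1/2$ of the identity. The last term in $F_{j+1}$ is then at most $\varepsilon_{j+1}/2$, which closes the induction.

The $P_j$ converge uniformly on $\mathbb T^d$ to some $P$. Passing to the limit at fixed $x$, the fundamental matrix of (9) equals
$$P(\omega+x\alpha)\,e^{x\varrho(\kappa)\Omega}\,P(\omega)^{-1}.$$
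It is bounded in $x$ and $\omega$.

It remains to show that $|\mathcal K|>0$. For any $\kappa'\ge\kappa_0$, the same $P_j$ conjugates the system at $\kappa'$ to one within $C(\varepsilon_j+|\kappa-\kappa'|)$ of $\rho_j\Omega$. Letting $j\to\infty$ gives
$$|\varrho(\kappa')-\varrho(\kappa)|\le C|\kappa'-\kappa|,$$
with $C$ independent of $\kappa\in\mathcal K$. So $\varrho$ is Lipschitz on $\mathcal K$. By continuity, $\varrho(\mathcal K)\supset\mathcal D\cap[\varrho(\kappa_0),\infty)$, and this set has positive measure by (10). Hence $|\mathcal K|>0$.

Bounded transfer matrices on a set of energies of positive measure imply a.c. spectrum for the half-line operator [S2]. The same then holds on the line, since Dirichlet decoupling is a finite-rank perturbation of the resolvent. ∎

## 8. Discrete operators

For $f\in C^r(\mathbb T^{d-1})$ consider the operator on $\ell^2(\mathbb Z)$ given by
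$$(H_{f,y}u)(x)=u(x+1)+u(x-1)+f(y+x\beta)u(x).$$

**Theorem C.** *With $\alpha=(\beta,1)$, Theorem A holds for these operators. Theorem B holds when $\|f\|_{C^r}$ is sufficiently small. In particular, for almost every single frequency, the threshold for generic absence of a.c. spectrum is $r=1$.*

*Proof.* For Theorem A, write the equation as $u(x+1)+u(x-1)=q(x)u(x)$, with $q(x)=E-\lambda f(y+x\beta)$. Use the integer points of half-open intervals, and replace integrals by sums. The following changes are needed.

* In Lemma 1, $U(x)$ has rows $\mathbf u(x),\mathbf u(x-1)$, and $Y(x+1)=(\mathrm{Id}-w(x)\Gamma(x))Y(x)$. The same expansion gives (2).
* Estimate (1) is replaced by $W(x,x+1)^2=1$. In Lemma 2, pairs of adjacent sites replace unit intervals.
* In Lemma 3, take $\phi_B\in C_c^\infty(0,3)$ with $\phi_B(1)=-\phi_B(2)=1$. Then $\det G=-\eta^2/4$.
* Restrict the functions of Lemma 6 to $\mathbb T^{d-1}\times\{0\}$. The points $x_0$ there are then integers.
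* In Section 6, use $z(x)=(u(x),u(x-1))^T$, for which $|b(x+1)-b(x)|\le C|z(x)|^{-2}$, and cut off by restriction.

The other steps are unchanged.

For Theorem B, take $E=2\cos\kappa$ with $\kappa\in[\pi/3,2\pi/3]$. A constant conjugacy, smooth in $\kappa$, turns the one-step matrix into $e^{\kappa\Omega}e^{f\Lambda_\kappa}$, with $\Lambda_\kappa$ nilpotent. Use the fibered rotation number. In the definition of $\mathcal D$, multiply the lower bound by a small constant, so that $\mathcal D\cap[1.2,1.9]$ has positive measure. Insert the same constant in the hypothesis of Lemma 8.

In that lemma take $\mathcal LY=e^{-\rho\Omega}Y(\cdot+\beta)e^{\rho\Omega}-Y$. Its multipliers are $e^{2i(\pi k\cdot\beta-\nu)}-1$. Separation on the circle gives the same inverse-square estimate. The conjugation formula becomes
$$e^{-Y(\cdot+\beta)}e^{\rho\Omega}e^Fe^Y=e^{\rho\Omega}e^{-Y-\mathcal LY}e^Fe^Y=e^{(\rho+a)\Omega}\exp\bigl(F-F^N+O(N^\tau|F|_s^2)\bigr).$$
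The iteration and the Lipschitz argument now apply with adjusted constants, and with $\|f\|_{C^r}$ as the small parameter in place of $1/\kappa$. For small $f$ the range of $\varrho$ contains $[1.2,1.9]$, so the resulting set of energies has positive measure. ∎
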